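\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Submetries of Hyperbolic Manifolds of Finite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the equidistant decompositions of real, complex, quaternionic and Cayley hyperbolic manifolds of finite volume: every nonconstant submetry of such a manifold is a finite orbifold covering. No regularity of the fibers is assumed; in particular they are not assumed to be manifolds. More generally, a nonconstant submetry of a hyperbolic space whose fibers are permuted by a lattice has discrete fibers.
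\end{abstract}

\maketitle

\section{Introduction}

A submetry (see Definition \ref{def:submetry}) is the quotient map of a decomposition of a metric space into closed, pairwise equidistant sets. Riemannian submersions, proper isometric actions and singular Riemannian foliations with closed leaves are special cases. The notion is due to Berestovskii \cite{ber}. Its structure theory was developed by Kapovitch and Lytchak \cite{kl} and by Lytchak and Wilking \cite{lw}.

Negative curvature is expected to rule out such decompositions on compact manifolds; compare the conjecture on metric foliations in \cite[Section 4.5]{gw}. For smooth Riemannian foliations this was proved by Walschap \cite{wal} in the locally symmetric case and by Zeghib \cite{zeg2} in general. T\"oben \cite{toe} excluded singular leaves for proper singular Riemannian foliations with sections on compact manifolds of nonpositive curvature. Lytchak \cite{lyt} did so for all singular Riemannian foliations on compact manifolds without conjugate points. In all these results the decomposition is {\it transnormal}: a geodesic that is normal to one leaf is normal to every leaf it meets.

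Submetries need not be transnormal. For example, the distance from a nowhere dense closed convex subset of a hyperbolic space is a submetry onto a half-line. If this subset is a disc in a hyperplane, then most normal geodesics that arrive at its rim cease to be normal there. The same happens for the decompositions of the plane and of the round $2$-sphere into spirals described by Sukhorebska \cite{suk}. So compactness of the base or of the total space does not exclude this behavior. In general the fibers are only sets of positive reach. To our knowledge it was not known whether a closed hyperbolic manifold of dimension at least three can have a nontrivial decomposition of this kind. We settle the problem for all negatively curved locally symmetric spaces of finite volume. By a {\it hyperbolic space} we mean a symmetric space of noncompact type and rank one.

\begin{thmintro}
Let $X$ be a hyperbolic space and let $M=\Gamma\backslash X$ be a manifold of finite volume. Every nonconstant submetry $P:M\to Y$ has finite fibers. Up to an isometry of the base, it is the projection $\Gamma\backslash X\to\Gamma'\backslash X$ for a lattice $\Gamma'\supset\Gamma$.
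\end{thmintro}

We prove this as Theorem \ref{main} in Section \ref{sec:submetries}. It has the following extension, which allows the induced leaves in the quotient to be nonclosed.

\begin{thmintro}
A submetry of a hyperbolic space whose fibers are permuted by a lattice is constant or has discrete fibers.
\end{thmintro}

See Theorem \ref{mainequiv}. Our method does not cover variable negative curvature, where the problem remains open.

In Section \ref{sec:submersions} we treat Riemannian submersions of class $C^{1,1}$. The squared Jacobians of the normal geodesic flow are exponential polynomials, and finite volume forces them to be constant. This idea is due to Zeghib \cite{zeg1}, who used it for rectifiable invariant sets of algebraic Anosov flows. The new part is Section \ref{sec:submetries}, where the normal vectors do not form an invariant set. We show that a geodesic which ceases to be normal can be rotated through a half-circle of such geodesics. Analytic continuation along the circle carries focal points from the reflected geodesic over to the straight one. As in \cite{toe} and \cite{lyt}, repeated reflection then produces more focal points than a single geodesic can have.

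\section{Riemannian Submersions}\label{sec:submersions}

Throughout the paper $X$ is a hyperbolic space of dimension $n\geq 2$, and $M$ is a complete connected manifold with universal covering $X$. For a unit vector $\xi$ let $\Lambda_\xi$ be the nonnegative square root of $-R(\cdot,\xi)\xi$. We scale the metric so that the maximal sectional curvature is $-1$. Then the eigenvalues of $\Lambda_\xi$ on $\xi^\perp$ lie in $\{1,2\}$.

A locally Lipschitz map defined on a measurable subset of a manifold has an approximate differential almost everywhere. We use the area formula for such maps, and the chain rule under locally bi-Lipschitz changes of variables.

\begin{definition}
Let $A$ be a measurable subset of a $k$-dimensional $C^1$ manifold and let $\xi:A\to T^1M$ be locally Lipschitz. For almost every $a\in A$, differentiating $\xi$ along a basis at $a$ gives Jacobi fields $J_1,\dots,J_k$ along $t\mapsto\exp(t\xi(a))$. We call
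$$G(t)=|J_1(t)\wedge\dots\wedge J_k(t)|^2$$
the {\it Gram function} of $\xi$ at $a$.
\end{definition}

The Gram function is defined up to a positive factor, and we write $G\sim G'$ for equality up to such a factor. If $\xi$ is a vector field along a submanifold, we use an orthonormal basis. Then $G(0)=1$, and $\sqrt{G(t)}$ is the Jacobian of $a\mapsto\exp(t\xi(a))$.

Since the curvature tensor is parallel and $J_i'\perp\xi$, we have
$$J_i(t)=\sum_{\lambda=-2}^{2}e^{\lambda t}E_{i,\lambda}(t)$$
with parallel fields $E_{i,\lambda}$. The spectral projections of $\Lambda_\xi$ are polynomials in $\xi$. So, for a fixed foot point, $E_{i,\lambda}(0)$ is a polynomial in $\xi$, $J_i(0)$ and $J_i'(0)$. Hence
\begin{equation}\label{eq:gram}
G(t)=\sum_{j=-4k}^{4k}c_je^{jt},
\end{equation}
where the $c_j$ are polynomials in these data. The {\it exponents} of $G$ are the integers $j$ with $c_j\neq0$. We call $G$ {\it balanced} if its set of exponents is invariant under $j\mapsto-j$. These notions do not change under a shift of $t$.

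\begin{lemma}\label{gram}
\begin{enumerate}
\item A nonzero Gram function has finitely many zeros.
\item If $G$ is bounded along a sequence $t_i\to\infty$, it has no positive exponent. If it is bounded along a sequence $t_i\to-\infty$, it has no negative exponent.
\item Let $r\geq2$ and let $\xi_1,\dots,\xi_r:A\to TM$ be locally Lipschitz maps whose values at each $a$ are orthonormal vectors with a common foot point. For almost every $a$, the Gram function of $\sum\omega_i\xi_i$ at $a$ is balanced for almost every $\omega\in S^{r-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements follow from \eqref{eq:gram}. For the third, fix a point $a$ at which all $\xi_i$ are approximately differentiable. The coefficients $c_j(\omega)$ are analytic on the connected manifold $S^{r-1}$, so each of them vanishes identically or only on a null set. Replacing $\omega$ by $-\omega$ reverses time, so $c_j(-\omega)=c_{-j}(\omega)$.
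\end{proof}

In real hyperbolic space the next lemma follows from Cartan's identity for isoparametric hypersurfaces. We give a proof for all hyperbolic spaces.

\begin{lemma}\label{hypersurface}
Let $Q\subset X$ be a smooth hypersurface with unit normal field $\xi$. If the operator $S=\nabla\xi$ on $TQ$ satisfies $S^2=\Lambda_\xi^2$ everywhere, then $S$ is definite.
\end{lemma}

\begin{proof}
Let $\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition of the Lie algebra of the isometry group, $\kappa$ its Killing form and $H\in\fp$ a unit vector. The eigenspaces $\fg_j$ of $\ad H$, $|j|\leq2$, form a grading. We have $\fg_{\pm2}=[\fg_{\pm1},\fg_{\pm1}]$ and $\fg_0=\RR H\oplus\fm$ with $\fm\subset\mathfrak k$. Put $\fn_\pm=\fg_{\pm1}\oplus\fg_{\pm2}$.

Locally there is a smooth map $g$ from $Q$ to the isometry group with $\xi=g_*H$. Let $\theta=g^{-1}dg=\sum_j\theta_j$, where $\theta_j$ has values in $\fg_j$. In a parallel frame, the $Q$-Jacobi field with initial value $V\in TQ$ is $\sum_je^{-jt}\theta_j(V)_\fp$. If $SV=\lambda V$, then $\Lambda_\xi^2V=\lambda^2V$, so this Jacobi field is $e^{\lambda t}$ times a parallel field. The projection $\fg_j\to\fp$ is injective for $j\neq0$. Therefore $\theta(V)\in\fm\oplus\fg_{-\lambda}$.

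Thus $\theta_0$ has values in $\fm$, and $\theta'=\theta-\theta_0$ identifies $TQ$ with a sum $\fa\oplus\fb$ of smooth graded subbundles $\fa\subset\fn_+$ and $\fb\subset\fn_-$. They correspond to the negative and the positive eigenvalues of $S$. For $a\in\fg_j$ and $b\in\fg_{-j}$ with $j\ne0$ we have $\kappa(a,b)=2\kappa(a_\fp,b_\fp)$. The eigenspaces of $S$ are orthogonal, so $\kappa(\fa,\fb)=0$. Since $\dim\fa+\dim\fb=n-1=\dim\fn_\pm$, the two bundles are annihilators of each other under the pairing of $\fn_+$ with $\fn_-$.

The connection $D=d+\ad\theta_0$ preserves $\kappa$ and the grading. We regard sections of $\fa\oplus\fb$ also as vector fields, but brackets will denote the bracket of $\fg$. For two such sections $p,q$ the Maurer--Cartan equation gives
\begin{equation}\label{eq:mc}
D_pq-D_qp+[p,q]'\in\fa\oplus\fb,\qquad \Omega(p,q)=-[p,q]_0.
\end{equation}
Here the prime denotes the part of nonzero degree, and $\Omega$ is the $\fm$-valued curvature form of $\theta_0$.

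Let $a$ be a section of $\fa\cap\fg_j$ and $b$ a section of $\fb$. Then $D_ba$ has degree $j$, while $D_ab$ and $[b,a]$ have only components of smaller degree. So \eqref{eq:mc} gives $D_b\fa\subset\fa$. In the same way $D_a\fb\subset\fb$. Passing to annihilators we see that $\fa$ and $\fb$ are parallel in all directions. Now \eqref{eq:mc} shows that $[\fa,\fa]\subset\fa$ and $[\fb,\fb]\subset\fb$.

Let $a\in\fa\cap\fg_1$, $b\in\fb\cap\fg_{-1}$ and $c=[a,b]=-\Omega(a,b)\in\fm$. The curvature preserves the parallel bundle $\fa$, so $\kappa(c,c)=\kappa([c,a],b)=0$. As $\kappa$ is definite on $\fm$, we get $c=0$. If $a$ and $b$ were both nonzero, then $\exp a$ and $\exp b$ would be commuting parabolic isometries with different fixed points at infinity, which is impossible. Hence $\fa\supset\fg_1$ or $\fb\supset\fg_{-1}$. Since $\fg_{\pm1}$ generates $\fn_\pm$, we conclude that $\fb=0$ or $\fa=0$.
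\end{proof}

\begin{proposition}\label{local}
Let $P$ be a $C^{1,1}$ Riemannian submersion from an open subset of $M$ onto a smooth Riemannian manifold $B$ of dimension $m\geq1$. Assume that for almost every unit vector of $B$, its horizontal lift along the fiber has constant Gram function at almost every point. Then $m=n$.
\end{proposition}

\begin{proof}
Let $\xi$ be such a lift and let $S$ be the tangential part of $\nabla\xi$ along the fiber. Then $2\tr S=G'(0)=0$. So for every smooth function $\varphi$ on $B$ we have $\Delta(\varphi\circ P)=(\Delta\varphi)\circ P$ almost everywhere. In harmonic coordinates on $B$, the components of $P$ are therefore weakly harmonic. Thus $P$ is smooth, and by continuity $G\equiv1$ for every horizontal unit vector $\xi$.

Assume $k=n-m\geq1$. In a parallel frame, $J_1\wedge\dots\wedge J_k$ is a finite sum $\sum e^{jt}w_j$ of constant norm. Looking at the largest and the smallest $j$, we find $w_j=0$ for $j\neq0$. So the span $\mathcal V$ of the $J_i$ is parallel along the geodesic and contains $J_i'$ and $J_i''$. The inclusion $J_i'(0)\in\mathcal V$, for all $\xi$, says that O'Neill's integrability tensor vanishes. The inclusion $J_i''(0)\in\mathcal V$ says that $\Lambda_\xi$ preserves the vertical space $\mathcal V$. With $\Lambda=\Lambda_\xi|\mathcal V$ we have
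$$\det\big(\cosh(t\Lambda)+\sinh(t\Lambda)\Lambda^{-1}S\big)=1\quad\mbox{for all } t.$$
So the symmetric operator $\Lambda\coth(t\Lambda)+S$ is invertible for $t\neq0$. It is positive for small $t>0$ and negative for small $t<0$. Letting $t\to\pm\infty$ gives $\Lambda\pm S\geq0$. The second derivative at $t=0$ of the logarithm of the determinant is
$$0=\tr\Lambda^2-\tr S^2=\tr\big((\Lambda-S)(\Lambda+S)\big).$$
Hence the product of these two nonnegative operators vanishes in either order, and $S^2=\Lambda^2$. In particular $S$ is invertible. Being traceless, it is indefinite.

The horizontal distribution is integrable with totally geodesic leaves. So $B$ is locally isometric to a totally geodesic submanifold of $X$, that is, to a line or to a negatively curved symmetric space. Let $\beta$ be a Busemann function of that space, regarded as a local function on $B$, and put $f=\beta\circ P$. Then $\xi=\nabla f$ is a horizontal unit field. The operator $\nabla\xi$ equals $\Lambda_\xi$ on the horizontal space and $S$ on the vertical space. Thus the level sets of $f$ contradict Lemma \ref{hypersurface}.
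\end{proof}

\begin{thm}\label{submersion}
Let $P:X\to B$ be a $C^{1,1}$ Riemannian submersion onto a complete smooth Riemannian manifold of positive dimension. If a torsion-free lattice $\Gamma$ permutes the fibers, then $\dim B=n$.
\end{thm}

\begin{proof}
Let $\mathcal S$ be the bundle of horizontal unit vectors. Let $\mu$ be the measure on $\mathcal S$ given by the volume of $X$ and of the unit spheres. It is also obtained by integrating the volume measures of the fibers of $P$ against the Liouville measure of $B$. The geodesic flow of $X$ preserves $\mathcal S$ and covers the geodesic flow of $B$. So its Jacobian with respect to $\mu$ is $\sqrt{G(t)}$, and
$$\int_{\Gamma\backslash\mathcal S}\sqrt{G(t)}\,d\mu=\mu(\Gamma\backslash\mathcal S)<\infty\quad\mbox{for all } t.$$
By Fatou's lemma and Lemma \ref{gram}(2), almost every Gram function is constant. Now apply Proposition \ref{local}.
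\end{proof}

\section{General Submetries}\label{sec:submetries}

\begin{definition}[\cite{ber}]\label{def:submetry}
A map $P:M\to Y$ to a metric space is a {\it submetry} if $P(B_r(x))=B_r(P(x))$ for all $x\in M$ and $r>0$.
\end{definition}

The base $Y$ is a proper length space, and $d(x,P^{-1}(y))=d(P(x),y)$. We put $m=\dim Y$ and $k=n-m$. We assume that $P$ is not constant, so $m\geq1$. We need the following results; see \cite[Theorems 1.1, 1.2 and 1.6]{kl} and \cite[Theorems 1.2 and 1.3]{lw}. For the last item see also the statements on quasigeodesics in Section 1.2 of each of these papers.

\begin{thm}[Kapovitch--Lytchak, Lytchak--Wilking]\label{structure}
\begin{enumerate}
\item Every fiber of $P$ has positive reach.
\item The set $Y_\reg$ of points with Euclidean tangent cone is open, dense and convex. It is a smooth Riemannian manifold, and over it $P$ is a $C^{1,1}$ Riemannian submersion.
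\item The union $Y^\circ$ of $Y_\reg$ and the stratum of codimension one is open in $Y$. It is a smooth Riemannian manifold with totally geodesic boundary and with interior $Y_\reg$.
\item For almost every unit vector of $Y_\reg$, the geodesic of $Y^\circ$ with this initial vector, reflected at $\partial Y^\circ$, is defined on all of $\RR$. The resulting flow preserves the Liouville measure.
\end{enumerate}
\end{thm}

We also recall some properties of a set $L$ of positive reach; see \cite[4.8, 4.15, 4.18]{fed}, and \cite{ban} for the independence of the metric. The tangent cone $\Tan(L,z)$ is convex, and its dimension is at most the Hausdorff dimension of $L$. A unit vector $h$ lies in the polar cone of $\Tan(L,z)$ if and only if $d(L,\exp th)=t$ for small $t>0$. In a chart we have
\begin{align}
\dist(z+te,L)&=o(t)&&\mbox{for } e\in\Tan(L,z),\ t\downarrow0,\label{eq:tan}\\
\dist(w-z,\Tan(L,z))&\leq C|w-z|^2&&\mbox{for } z,w\in L,\label{eq:reach}
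\end{align}
with a locally uniform constant $C$.

Let $\sigma:\RR\to Y^\circ$ be a reflected geodesic as in Theorem \ref{structure}(4). Since $\partial Y^\circ$ is totally geodesic, $\sigma$ meets it transversally and at a discrete set of times. We call these the {\it wall times}, and all other times {\it regular}. Put $L_t=P^{-1}(\sigma(t))$.

For regular $s$, the fiber $L_s$ is a $k$-dimensional $C^{1,1}$ submanifold, and the horizontal lift $\xi_s$ of $\sigma'(s)$ is a locally Lipschitz normal field along it. For $x\in L_s$ let
$$c_x(t)=\exp\big((t-s)\xi_s(x)\big),\qquad t\in\RR.$$
Let $G_x$ be the Gram function of $\xi_s$ at $x$ with the same shift of time, so that $G_x(s)=1$. Let $I_x$ be the largest interval around $s$ on which $P\circ c_x=\sigma$. It is closed, and its finite endpoints are wall times. Note that $c_x$ and $G_x$ are defined on all of $\RR$, even if $I_x$ is bounded.

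If $s'\in I_x$ is regular and $x'=c_x(s')$, then $c_{x'}=c_x$. So on the closed set $\{x\in L_s\mid s'\in I_x\}$ the {\it transport} $x\mapsto x'$ is injective and locally Lipschitz, and its inverse is again a transport. In particular transports and their inverses preserve null sets. By the chain rule,
\begin{equation}\label{eq:transport}
G_{x'}\sim G_x\quad\mbox{for almost every $x$ in this set.}
\end{equation}
If there is no wall time between $s$ and $s'$, the transport is a bijection $L_s\to L_{s'}$.

We first describe what happens at a wall time $\tau$. Let $y=\sigma(\tau)$ and $L=L_\tau$, and let $\nu$ be the inner unit normal of $\partial Y^\circ$ at $y$. Then $\sigma$ arrives with velocity $u-b\nu$ and leaves with velocity $u+b\nu$, where $u\in T_y\partial Y^\circ$ and $b>0$. For $z\in L$ let $H_z$ be the polar cone of $\Tan(L,z)$. For a unit vector $h\in H_z$, the curve $P(\exp th)$ is a minimizing geodesic for small $t\geq0$. We denote its initial vector by $\bar h$ and call $h$ a {\it lift} of $\bar h$. As $P$ is a submetry, every unit vector in the half-space $T_yY^\circ$ has a lift at every $z\in L$.

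\begin{lemma}\label{wall}
There are linear isometries $T_y\partial Y^\circ\to E_z\subset H_z$ that depend locally Lipschitz continuously on $z\in L$ and have the following property. Let $U=U(z)$ be the image of $u$ and let $C_z=H_z\cap E_z^\perp$. Then the lifts of $\pm u+b\nu$ at $z$ are exactly the vectors $\pm U+bv$ with $v\in C_z$ and $|v|=1$.
\end{lemma}

\begin{proof}
Since $P$ is $1$-Lipschitz, $\langle h,h'\rangle\leq\langle\bar h,\bar h'\rangle$ for unit vectors $h,h'\in H_z$. Let $\bar e$ be a unit vector tangent to $\partial Y^\circ$. The inequality shows that every lift of $\bar e$ is opposite to every lift of $-\bar e$. So $\bar e$ has a unique lift $e$, and $-e$ lifts $-\bar e$. Applying the inequality to $\pm e$ gives $\langle h,e\rangle=\langle\bar h,\bar e\rangle$ for all unit $h\in H_z$.

Hence $\bar e\mapsto e$ extends to a linear isometry onto a subspace $E_z\subset H_z$, and the $E_z$-component of $h$ corresponds to the tangential component of $\bar h$. A unit vector of the half-space is determined by its tangential component. As $H_z$ is a convex cone, $H_z=E_z\oplus C_z$. This gives the description of the lifts.

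Choose $\eps>0$ such that the geodesic of $\partial Y^\circ$ with initial vector $\bar e$ is minimizing on $[-\eps,\eps]$. Let $f_\pm$ be the distance functions from the fibers over its endpoints. They are locally semiconcave near $L$, and $f_++f_-\geq2\eps$ with equality on $L$. On the set where the sum of two semiconcave functions attains its minimum, both are differentiable with locally Lipschitz gradients (see \cite{fat}). So $e=\nabla f_-$ is locally Lipschitz along $L$.
\end{proof}

Let $Z=Z_\tau\subset TM$ be the set of all unit vectors in the cones $C_z$, $z\in L$. Choose $s_-<\tau<s_+$ such that $\tau$ is the only wall time in $[s_-,s_+]$. For $v\in Z$ put
$$c_v^\pm(t)=\exp\big((t-\tau)(U\pm bv)\big).$$
By Lemma \ref{wall}, the $c^-_v$ are exactly the geodesics that project to $\sigma$ on $[s_-,\tau]$, and the $c_v^+$ are exactly those that do so on $[\tau,s_+]$. (All geodesics have unit speed.) It follows that $Z$ is closed, and that the maps $v\mapsto c_v^\pm(s_\pm)$ are locally bi-Lipschitz homeomorphisms $Z\to L_{s_\pm}$. We use either of them to define null sets in $Z$, and we write $G_v^\pm$ for the Gram function $G_x$ at $x=c_v^\pm(s_\pm)$.

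Again by Lemma \ref{wall}, the geodesic $c_v^-$ continues to project to $\sigma$ after time $\tau$ if and only if $-v\in Z$. The same condition decides whether $c_v^+$ projects to $\sigma$ before time $\tau$. So the failure of transnormality at $\tau$ is recorded by the open subset
$$Z^*=Z_\tau^*=\{v\in Z\mid -v\notin Z\}$$
of $Z$. Our aim is to show that it is empty if $M$ has finite volume.

The next lemma provides the axis for a rotation. The Lipschitz estimate in its proof is of a kind familiar from the study of sets of positive reach; compare \cite{rz}.

\begin{lemma}\label{axis}
The fiber $L$ is a countable union of Borel sets, on each of which there is a locally Lipschitz unit vector field $\ell$ with $\pm\ell(z)\in C_z$.
\end{lemma}

\begin{proof}
Let $T_z$ be the span of $\Tan(L,z)$. It is orthogonal to $E_z$. The fiber $L$ is a locally Lipschitz image of $L_{s_+}$, so $\dim T_z\leq k$ and $\dim(T_z\oplus E_z)\leq n-1$. Every unit vector $\ell$ orthogonal to $T_z\oplus E_z$ satisfies $\pm\ell\in C_z$. So it suffices to cover $L$ by countably many Borel sets on which $T_z$ has constant dimension and is locally Lipschitz in $z$.

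We work on a compact part of $L$ inside a chart. For $j\geq0$ and small rational $\delta>0$, let $K_{j,\delta}$ be the closed set of all $z$ with the following property: for every $r\in(0,\delta)$ there are $w_1,\dots,w_j\in L$ such that
$$|w_i-z|\leq r\quad\mbox{and}\quad|(w_1-z)\wedge\dots\wedge(w_j-z)|\geq\delta r^j.$$
By \eqref{eq:tan} and \eqref{eq:reach}, $\dim T_z\geq j$ holds if and only if $z\in K_{j,\delta}$ for some $\delta$. So the sets $\{z\in K_{j,\delta}\mid\dim T_z=j\}$ form a countable Borel cover.

Let $z\ne z'$ lie in one of these sets, with $r=|z-z'|<\delta$, and choose $w_i$ as above. By \eqref{eq:reach}, the vectors $(w_i-z)/r$ have distance $O(r)$ from $T_z$. Writing $w_i-z=(w_i-z')-(z-z')$, we see that they also have distance $O(r)$ from $T_{z'}$. Their lengths are at most $1$, and their wedge product has length at least $\delta$. Thus $T_z$ and $T_{z'}$ both have distance $O(r)$ from their span, with constants that depend only on $C$, $\delta$ and $n$.
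\end{proof}

The following proposition is the main step. It does not use the volume of $M$.

\begin{proposition}\label{rotation}
Let $k\geq1$. For almost every $v\in Z_\tau^*$ the following holds.
\begin{enumerate}
\item $G_v^+(\tau)=0$.
\item Every wall time that is a zero of $G_v^+$ is a zero of $G_v^-$.
\item If $m=1$, then $G_v^+$ is balanced.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z'$ be the part of $Z^*$ over one of the sets of Lemma \ref{axis}. A vector $v\in Z'$ is different from $\pm\ell$. So
$$v=\cos\vartheta\;v_0+\sin\vartheta\;\ell$$
with $|\vartheta|<\pi/2$ and a unit vector $v_0\perp\ell$. The convex cone $C_z$ contains the line $\RR\ell$ and the vector $v$, but not $-v$. Therefore the whole open half-circle from $-\ell$ through $v$ to $\ell$ lies in $Z'$.

In particular, every nonempty fiber of the foot point map $Z^*\to L$ is infinite. Over a compact subset of $L$ the Jacobian of this map has a finite integral. By the area formula the integral must then be zero. This proves (1).

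Put $w=-\sin\vartheta\;v_0+\cos\vartheta\;\ell$ and
$$r_\alpha v=\cos\alpha\;v+\sin\alpha\;w\quad\mbox{for all }\alpha\in\RR.$$
The maps $\vartheta$ and $w$ are locally Lipschitz on $Z'$. Call $\alpha$ {\it allowed} for $v$ if $|\vartheta+\alpha|<\pi/2$. The map $r_\alpha$ is a locally bi-Lipschitz bijection between the subsets $\{|\vartheta+\alpha|<\pi/2\}$ and $\{|\vartheta-\alpha|<\pi/2\}$ of $Z'$, with inverse $r_{-\alpha}$. This has the following consequence.

\smallskip
$(*)$ {\it Let $N\subset Z'$ be a Borel set. Assume that for almost every $v$, the allowed $\alpha$ with $r_\alpha v\in N$ form a null set. Then $N$ is a null set.}
\smallskip

Indeed, by Fubini's theorem $r_\alpha^{-1}(N)$ is null for almost every $\alpha$. Hence so is its image $N\cap\{|\vartheta-\alpha|<\pi/2\}$, and countably many of these sets cover $N$.

At almost every $v\in Z'$ the maps $U$, $v$ and $w$ are approximately differentiable. At such a point let $G_v(\alpha,t)$ be the Gram function of the unit field $U+b\,r_\alpha v$, with time shifted by $\tau$ and with a basis independent of $\alpha$. By \eqref{eq:gram} it is analytic in $\alpha\in\RR$. Since $r_\pi v=-v$, we have
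$$G_v(0,\cdot)\sim G_v^+\quad\mbox{and}\quad G_v(\pi,\cdot)\sim G_v^-$$
almost everywhere. By the chain rule and Fubini's theorem,
\begin{equation}\label{eq:rotate}
G_v(\alpha,\cdot)\sim G^+_{r_\alpha v}\quad\mbox{for almost every $v$ and almost every allowed $\alpha$.}
\end{equation}

Fix a wall time $\tau'$ and let $A=\{v\in Z'\mid G_v^+(\tau')=0\}$. Let $N$ be the set of those $v\in A$ whose half-circle meets $A$ in a set of length zero. Every half-circle meets $N$ in a set of length zero, so $N$ is null by $(*)$. By \eqref{eq:rotate}, for almost every $v\in A$ the analytic function $\alpha\mapsto G_v(\alpha,\tau')$ vanishes on a set of positive measure. So it also vanishes at $\alpha=\pi$. There are only countably many wall times, and (2) follows.

If $m=1$, then $U=0$ and $b=1$. By Lemma \ref{gram}(3), applied to the pair $v,w$, the function $G_v(\alpha,\cdot)$ is balanced for almost all $v$ and $\alpha$. Now (3) follows from \eqref{eq:rotate} and $(*)$.
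\end{proof}

From now on $M$ has finite volume.

\begin{lemma}\label{typical}
Let $k\geq1$. For almost every initial vector, the curve $\sigma$ has the following properties at all regular times $s$.
\begin{enumerate}
\item For almost every $x\in L_s$ with $\sup I_x=\infty$, the function $G_x$ has no positive exponent. For almost every $x\in L_s$ with $\inf I_x=-\infty$, it has no negative exponent.
\item If $m\geq2$, then $G_x$ is balanced for almost every $x\in L_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the coarea formula, $y\mapsto\vol_k P^{-1}(y)$ is integrable on $Y_\reg$. The Liouville measure is invariant. So by Fatou's lemma, almost every $\sigma$ has regular times $t_i\to\infty$ for which $\vol_kL_{t_i}$ is bounded. Let $A=\{x\in L_s\mid\sup I_x=\infty\}$. Transports are injective, so the area formula gives
$$\int_A\sqrt{G_x(t_i)}\,dx\leq\vol_kL_{t_i}\quad\mbox{for } t_i>s.$$
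Fatou's lemma and Lemma \ref{gram}(2) yield the first half of (1). The second half follows by reversing time.

Let $m\geq2$ and $y\in Y_\reg$. We apply Lemma \ref{gram}(3) to the horizontal lifts of an orthonormal basis of $T_yY$. It shows that the lift of almost every unit vector at $y$ has a balanced Gram function almost everywhere on the fiber. By the invariance of the Liouville measure, almost every $\sigma$ satisfies (2) at all regular rational times. By \eqref{eq:transport} it then does so at all regular times.
\end{proof}

\begin{proposition}\label{complete}
Let $k\geq1$ and let $\sigma$ be as in Lemma \ref{typical}. Then $Z_\tau^*$ is empty for every wall time $\tau$. For every regular $s$, the function $G_x$ is constant for almost every $x\in L_s$.
\end{proposition}

\begin{proof}
For almost every $v\in Z_\tau^*$ the function $G_v^+$ is balanced, by Lemma \ref{typical}(2) if $m\geq2$ and by Proposition \ref{rotation}(3) if $m=1$. It is not constant, since $G_v^+(\tau)=0$ and $G_v^+(s_+)=1$. So it has a positive exponent. By Lemma \ref{typical}(1), for almost every $v\in Z^*_\tau$ the geodesic $c_v^+$ ceases to project to $\sigma$ at some wall time $\tau'>\tau$. This means that $c_v^+=c_{v'}^-$ for a unique $v'\in Z_{\tau'}^*$, which we call the {\it successor} of $v$.

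For fixed $\tau$ and $\tau'$, the map $v\mapsto v'$ is the restriction of a transport, composed with our identifications of $Z_\tau$ and $Z_{\tau'}$ with regular fibers. So preimages of null sets under this map are null, and $G_v^+\sim G_{v'}^-$ almost everywhere by \eqref{eq:transport}.

There are countably many wall times. After discarding countably many null sets, we obtain for almost every $v_0\in Z_\tau^*$ an infinite sequence of successors $v_i\in Z_{\tau_i}^*$, with $\tau=\tau_0<\tau_1<\cdots$, such that Proposition \ref{rotation} holds at each $v_i$ and $G_{v_i}^+\sim G_{v_{i+1}}^-$. By part (2) of that proposition, every wall time that is a zero of $G_{v_{i+1}}^+$ is a zero of $G_{v_i}^+$. By part (1), $\tau_i$ is a zero of $G_{v_i}^+$. Hence $G_{v_0}^+$ vanishes at all $\tau_i$, which contradicts Lemma \ref{gram}(1).

So $Z_\tau^*$ is a null set. It corresponds to an open subset of the manifold $L_{s_+}$, and is therefore empty. Consequently $I_x=\RR$ for all $x\in L_s$, and the last statement follows from Lemma \ref{typical}(1).
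\end{proof}

We can now prove the results stated in the introduction.

\begin{thm}\label{main}
Let $M=\Gamma\backslash X$ have finite volume. Every nonconstant submetry $P:M\to Y$ has finite fibers. Up to an isometry of the base, it is the projection $\Gamma\backslash X\to\Gamma'\backslash X$ for a lattice $\Gamma'\supset\Gamma$.
\end{thm}

\begin{proof}
Suppose $k\geq1$. By Lemma \ref{typical} and Proposition \ref{complete}, the restriction of $P$ to $P^{-1}(Y_\reg)$ satisfies the assumption of Proposition \ref{local}. This gives $k=0$, a contradiction.

So the regular fibers are discrete. As $Y_\reg$ is convex, transports show that they all have the same cardinality $N$. It is finite, because $N\vol Y_\reg\leq\vol M$. The Hausdorff distance between two fibers is the distance between their images, and $Y_\reg$ is dense. Hence every fiber has at most $N$ points.

In particular, at a wall time each $C_z$ is a line and $Z^*$ is empty. So if $\sigma$ is as in Theorem \ref{structure}(4), every geodesic of $M$ that initially projects to $\sigma$ does so for all times.

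Let $\tilde P:X\to Y$ be the lift of $P$, and let $\Gamma'\supset\Gamma$ be the group of isometries $g$ of $X$ with $\tilde P\circ g=\tilde P$. Over $Y_\reg$ the map $\tilde P$ is a local isometry, so $\Gamma'$ is discrete and hence a lattice. Let $x,x'$ lie in one regular fiber of $\tilde P$. Local isometries of $X$ extend, so there is an isometry $g$ with $gx=x'$ and $\tilde P\circ g=\tilde P$ near $x$. By the previous paragraph, this identity persists along almost every geodesic starting near $x$. By continuity $g\in\Gamma'$.

Thus the induced submetry $\Gamma'\backslash X\to Y$ is injective over the dense set $Y_\reg$. The argument with Hausdorff distances shows that it is injective everywhere. An injective submetry is an isometry.
\end{proof}

\begin{thm}\label{mainequiv}
Let $P:X\to Y$ be a submetry whose fibers are permuted by a lattice $\Gamma$. Then $P$ is constant or has discrete fibers.
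\end{thm}

\begin{proof}
By Selberg's lemma we may assume that $\Gamma$ is torsion-free. It acts isometrically on the proper space $Y$. Let $\bar\Gamma$ be the closure of its image in the isometry group of $Y$. The orbits of $\bar\Gamma$ are closed, and $P$ induces a submetry $\Gamma\backslash X\to\bar\Gamma\backslash Y$.

If this submetry is not constant, it has finite fibers by Theorem \ref{main}. Then the fibers of $P$ are discrete. If it is constant, then $\bar\Gamma$ is transitive on $Y$, so $Y=Y_\reg$. By Theorem \ref{structure}(2), $P$ is constant or a $C^{1,1}$ Riemannian submersion onto a smooth manifold of positive dimension. In the second case Theorem \ref{submersion} applies.
\end{proof}

\begin{remark}
The examples in the introduction show how the assumptions enter. For the distance from a disc in a hyperbolic space, the normal geodesics leaving the rim remain normal forever; finite volume excludes this through Lemma \ref{typical}. For the spirals on the $2$-sphere, the Gram functions are periodic and have infinitely many zeros; negative curvature excludes this through Lemma \ref{gram}(1). The rank one assumption is needed in Lemma \ref{gram}(3), because in higher rank the exponents vary with the direction.
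\end{remark}

\begin{thebibliography}{99}

\bibitem{ban} V. Bangert, {\it Sets with positive reach}, Arch. Math. {\bf 38} (1982), 54--57.

\bibitem{ber} V. N. Berestovskii, {\it ``Submetries'' of three-dimensional forms of nonnegative curvature}, Sibirsk. Mat. Zh. {\bf 28} (1987), no. 4, 44--56.

\bibitem{fat} A. Fathi, {\it Regularity of $C^1$ solutions of the Hamilton--Jacobi equation}, Ann. Fac. Sci. Toulouse Math. (6) {\bf 12} (2003), 479--516.

\bibitem{fed} H. Federer, {\it Curvature measures}, Trans. Amer. Math. Soc. {\bf 93} (1959), 418--491.

\bibitem{gw} D. Gromoll and G. Walschap, {\it Metric foliations and curvature}, Progress in Mathematics 268, Birkh\"auser, 2009.

\bibitem{kl} V. Kapovitch and A. Lytchak, {\it The structure of submetries}, Geom. Topol. {\bf 26} (2022); arXiv:2007.01325.

\bibitem{lyt} A. Lytchak, {\it Singular Riemannian foliations on spaces without conjugate points}, in: Differential Geometry, World Scientific, 2009.

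\bibitem{lw} A. Lytchak and B. Wilking, {\it Smoothness of submetries}, arXiv:2411.15324.

\bibitem{rz} J. Rataj and L. Zaj\'{\i}\v{c}ek, {\it On the structure of sets with positive reach}, Math. Nachr. {\bf 290} (2017).

\bibitem{suk} D. Sukhorebska, {\it Submetry onto one-dimensional space}, arXiv:2604.20562.

\bibitem{toe} D. T\"oben, {\it Singular Riemannian foliations on nonpositively curved manifolds}, Math. Z. {\bf 255} (2007); arXiv:math/0509258.

\bibitem{wal} G. Walschap, {\it Foliations of symmetric spaces}, Amer. J. Math. {\bf 115} (1993).

\bibitem{zeg1} A. Zeghib, {\it Sur une notion d'autonomie de syst\`emes dynamiques, appliqu\'ee aux ensembles invariants des flots d'Anosov alg\'ebriques}, Ergodic Theory Dynam. Systems {\bf 15} (1995).

\bibitem{zeg2} A. Zeghib, {\it Subsystems of Anosov systems}, Amer. J. Math. {\bf 117} (1995).

\end{thebibliography}

\end{document}
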